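\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\ve}{\varepsilon}
\newcommand{\W}{\mathcal W}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The generalized Zakharov-Kuznetsov equation]{The 2D generalized Zakharov-Kuznetsov equation below the ground state: Scattering and blow-up results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Farah, Linares, and Pastor proved that the $H^1(\R^2)$ solutions of $u_t+\p_x\Delta u+\p_x(u^{k+1})=0$ lying below the ground state are global, and asked whether they all scatter. We show that they do for every sufficiently large integer $k$, with no assumption of smallness, decay, or symmetry. For every odd $k\geq5$ we prove scattering up to the ground state for data even in $y$, and up to $97\%$ of the threshold for arbitrary data. For odd $k\geq5$ we also show that reversing the gradient condition forces blow-up in finite or infinite time.
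\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of real solutions of the initial-value problem (IVP) for the generalized Zakharov-Kuznetsov (gZK) equation
\begin{equation}\label{gzk}
\begin{cases}
u_t+\p_x\Delta u+\p_x(u^{k+1})=0, \qquad (x,y)\in\R^2,\ t\in\R,\\
u(x,y,0)=u_0(x,y),
\end{cases}
\end{equation}
where $k\geq3$ is an integer. The quadratic equation goes back to the work of Zakharov and Kuznetsov \cite{ZK} on magnetized plasmas, and \eqref{gzk} is a planar analogue of the focusing generalized KdV equation. The mass and the energy,
$$
M(u)=\int u^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac1{k+2}\int u^{k+2},
$$
are conserved. The scaling $u\mapsto\lambda^{2/k}u(\lambda x,\lambda y,\lambda^3t)$ maps solutions to solutions and preserves the $\dot H^{s_k}$ norm, $s_k=1-2/k$.

The local theory is by now well understood. Linares and Pastor \cite{LP1} proved local well-posedness in a range of spaces that includes $H^1$. All $s>s_k$ were reached by Farah, Linares, and Pastor \cite{FLP} for $k>8$ and by Ribaud and Vento \cite{RV} for $k\geq4$. Gr\"unrock \cite{Gr} then treated $\dot H^{s_k}$ itself for all $k\geq3$.

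Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^{k+1}=0$, so that $Q(x-t,y)$ is a solitary wave. Consider the scale-invariant quantities
$$
\Theta(f)=\frac{E(f)^{s_k}M(f)^{1-s_k}}{E(Q)^{s_k}M(Q)^{1-s_k}}\quad(\text{if }E(f)\geq0),\qquad
\Gamma(f)=\frac{\|\nabla f\|_{L^2}^{2s_k}M(f)^{1-s_k}}{\|\nabla Q\|_{L^2}^{2s_k}M(Q)^{1-s_k}}.
$$
Write $U(t)=e^{-t\p_x\Delta}$. A global solution \emph{scatters} if there are $f_\pm\in H^1$ with $\|u(t)-U(t)f_\pm\|_{H^1}\to0$ as $t\to\pm\infty$. Our starting point is the following result.

\begin{theorem}[\cite{FLP}, Theorems 1.3 and 1.5]\label{old}
Let $k\geq3$ and $u_0\in H^1(\R^2)$. If
\begin{equation}\label{below}
E(u_0)\geq0,\qquad \Theta(u_0)<1,\qquad \Gamma(u_0)<1,
\end{equation}
then the solution of \eqref{gzk} is global. It scatters if $u_0$ is small enough in $H^1\cap L^{2(k+1)/(2k+1)}$.
\end{theorem}

Whether \eqref{below} alone implies scattering is asked in \cite[Remark 1.6]{FLP}. The critical theory of \cite{Gr} gives scattering for data small in $\dot H^{s_k}$; see also \cite{Sh} for decay rates and \cite{CoK} for $k=2$. To our knowledge, every previous scattering theorem for \eqref{gzk} requires small data. For KdV-type equations, large data results are available in the defocusing case \cite{Do,FLPV,CLS}, where they rest on Tao's monotonicity formula \cite{Ta}. Our main result answers the question for all but finitely many $k$.

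\begin{theorem}\label{large}
There is an absolute constant $k_0$ such that, for every integer $k\geq k_0$ and every $u_0\in H^1(\R^2)$ satisfying \eqref{below}, the solution of \eqref{gzk} scatters.
\end{theorem}

The threshold is optimal, since the solitary wave has $\Theta=\Gamma=1$. Following Kenig and Merle \cite{KM}, we reduce the problem to excluding a solution that is compact modulo translations. As in \cite{Ta}, we do so by comparing the speeds of two centers, but our second center is different. For large $k$, the embedding $H^1\subset L^{k+2}$ is nearly saturated only by logarithmic spikes, a phenomenon familiar from elliptic problems \cite{RW}. We show that a compact solution carries exactly one spike at all times, and that the spike moves strictly faster than the center of mass.

A second argument reaches small odd powers. Set
$$
\lambda_k=\frac{\sqrt3\,k}{2(k+1)},\qquad \Theta_k=\lambda_k^{2/k}\Big(\frac{k-2\lambda_k}{k-2}\Big)^{1-2/k}.
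$$

\begin{theorem}\label{odd}
Let $k\geq5$ be odd and let $u_0\in H^1(\R^2)$ satisfy \eqref{below}. The solution of \eqref{gzk} scatters in each of the following cases.
\begin{itemize}
\item[(i)] $\Theta(u_0)<\Theta_k$. Here $\Theta_k>0.97$ for all $k\geq5$, and $\Theta_k\to1$ as $k\to\infty$.
\item[(ii)] $u_0$ is even in $y$.
\end{itemize}
\end{theorem}

The proof uses a virial identity in the transverse variable, of the kind known for the Kadomtsev-Petviashvili equation \cite{Sa}. Coercivity of a virial functional in only some of the variables was exploited for the Schr\"odinger equation in \cite{AC}. The identity forces a compact solution to leave every horizontal strip, and we prevent this by using the sign of $u^{k+1}$. Pairing that sign with functionals linear in $u$ is an idea of Mu\~noz and Ponce \cite{MP}; see also \cite{MMPP}.

The same argument shows that the condition $\Gamma(u_0)<1$ cannot be dropped.

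\begin{theorem}\label{blow}
Let $k\geq5$ be odd and $u_0\in H^1(\R^2)$. Assume that $\Gamma(u_0)>1$, and that either $E(u_0)\leq0$ or $\Theta(u_0)<1$. If $(T_-,T_+)$ is the maximal interval of existence, then $\|\nabla u(t)\|_{L^2}$ is unbounded on $[0,T_+)$ and on $(T_-,0]$.
\end{theorem}

This covers all data of negative energy. It is the analogue of a theorem of Holmer and Roudenko \cite{HR} for the Schr\"odinger equation. The closest results for gZK concern data near $Q$: instability for $k\geq3$ \cite{FHR} and blow-up for $k=2$ \cite{FHRY,BGMY}.

\begin{remark}
We do not settle the question of \cite{FLP} for every $k$, and we have not computed $k_0$. The cases left open are $k=3$, even $k<k_0$, and, for odd $5\leq k<k_0$, data that are not even in $y$ and satisfy $\Theta_k\leq\Theta(u_0)<1$. Theorem \ref{blow} does not decide whether $T_\pm$ are finite.
\end{remark}

Section \ref{prel} contains the variational and dispersive estimates, and Section \ref{comp} the reduction to compact solutions. Theorems \ref{large}, \ref{odd}, and \ref{blow} are proved in Sections \ref{seclarge}, \ref{secodd}, and \ref{secblow}.

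\section{Notation and Preliminaries}\label{prel}

From now on $k\geq5$, $q=k+2$, $F=u^{k+1}$, and $\bx=(x,y)$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, and $\|f\|_{H^1}^2=\|f\|_2^2+\|\nabla f\|_2^2$. The operator $P_{\leq K}$ has symbol $p(\zeta/K)$, where $p$ is smooth and radial, $0\leq p\leq1$, $p=1$ for $|\zeta|\leq1$, and $p=0$ for $|\zeta|\geq2$. We put $P_K=P_{\leq K}-P_{\leq K/2}$. In this section and in Section \ref{seclarge}, implicit constants do not depend on $k$.

Let $m=M(Q)$. The Pohozaev identities (see \cite[Section 4]{FLP}) give
$$
\|Q_x\|_2^2=\|Q_y\|_2^2=\tfrac k4m,\qquad d:=\|Q\|_{H^1}^2=\|Q\|_q^q=\tfrac q2m,\qquad E(Q)=\tfrac{k-2}4m.
$$
To $f\in H^1$ we attach the following numbers, all equal to $1$ at $Q$:
$$
\alpha=\frac{\|f_x\|_2^2}{\|Q_x\|_2^2},\quad \beta=\frac{\|f_y\|_2^2}{\|Q_y\|_2^2},\quad g=\frac{\alpha+\beta}2,\quad \gamma=\frac{M(f)}m,\quad \nu=\frac1d\int f^q,
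$$
$$
e=\frac{E(f)}{E(Q)}=\frac{kg-2\nu}{k-2},\qquad J=s_ke+(1-s_k)\gamma,\qquad J_0=s_kg+(1-s_k)\gamma.
$$
By the arithmetic-geometric mean inequality, $\Gamma\leq J_0$, and $\Theta\leq J$ when $e\geq0$. Weinstein's sharp inequality \cite{W} reads $\|f\|_q^q\leq d\gamma g^{k/2}$. Applying it to $f(\lambda x,y/\lambda)$ and optimizing in $\lambda$, we get
\begin{equation}\label{gn}
|\nu|\leq \|f\|_q^q/d\leq\gamma(\alpha\beta)^{k/4}\leq g\,\Gamma^{k/2}.
\end{equation}
Since $\gamma^{2/q}g^{k/q}\leq(2\gamma+kg)/q=\|f\|_{H^1}^2/d$, we also have
\begin{equation}\label{sob}
\|Q\|_q^k\,\|f\|_q^2\leq\|f\|_{H^1}^2,\qquad\text{with equality at }f=Q.
\end{equation}

\begin{lemma}\label{var}
The following hold.
\begin{itemize}
\item[(i)] If $\Gamma\leq1$, then $\nu\leq g\leq e$. In particular, $J_0\leq1$ implies $J_0\leq J$.
\item[(ii)] The set $\W=\{J<1,\ J_0<1\}$ is invariant under the flow. Every nonzero $u_0$ satisfying \eqref{below} has a rescaling in $\W$ with $J=\Theta(u_0)$.
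\item[(iii)] Let $\gamma=1$ and $e<1$. Then either $g<1$ and $\nu<\min(\alpha,\beta,1)$, or $g>1$ and $\nu>\max(\alpha,\beta,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{gn}. The invariance in (ii) follows from (i) and continuity, and the rescaling is the one for which $e=\gamma$.

In (iii), if $g\leq1$ then $\nu\leq g\leq e<1$. If $g>1$, then $e<g$ gives $\nu>g>1$. Suppose that $\nu$ lies between $\beta$ and $1$. The function $b\mapsto b+\nu^{4/k}/b$ is monotone on each side of $\nu^{2/k}$, and this minimum point lies between $\nu$ and $1$. Hence \eqref{gn} gives $\alpha+\beta\geq\beta+\nu^{4/k}/\beta\geq\nu+\nu^{4/k-1}$. By the arithmetic-geometric mean inequality,
$$
(k-2)e\geq\tfrac k2\nu^{4/k-1}+\tfrac{k-4}2\nu\geq k-2,
$$
a contradiction. The same applies to $\alpha$.
\end{proof}

We now turn to the linear flow.

\begin{lemma}\label{lin}
The following estimates hold globally in time.
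\begin{itemize}
\item[(i)] {\bf(Decay and Strichartz estimates)} $\|U(t)f\|_\infty\lesssim|t|^{-2/3}\|f\|_1$ and $\|U(t)f\|_{L^5_{xyt}}\lesssim\|f\|_2$.
\item[(ii)] {\bf(Smoothing effect)} $\|\p_xU(t)f\|_{L^\infty_xL^2_{yt}}\lesssim\|f\|_2$.
\item[(iii)] {\bf(Maximal function)} $\|U(t)f\|_{L^4_{xy}L^\infty_t}\lesssim\|f\|_{\dot H^{1/2}}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is from \cite{LP}, see also \cite[Lemma 2.1 and Proposition 5.1]{FLP}. Part (ii) is \cite[Theorem 2.2]{Fa}, and (iii) is in \cite[Section 3.2]{Gr}.
\end{proof}

On a time interval $I$ we use the spaces
$$
S=L^{5k/4}_xL^{10k/3}_{yt},\qquad Y=L^5_xL^{40/3}_{yt},\qquad N=L^1_xL^2_{yt},\qquad L^5=L^5_{xyt},
$$
which are modelled on those of \cite{KPV}. The norm of $S(\R)$ is scale invariant. With $A_j=\exp(4^{-j}\Delta)$, set
$$
\|u\|_X=\|u\|_{L^\infty_tH^1}+\|u\|_{L^5}+\|\nabla u\|_{L^5}+\|u\|_Y+\sup_{j\geq0}2^{j/2}\|u-A_ju\|_Y.
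$$

\begin{proposition}\label{str}
Let $\mathcal DG=\int_{t_0}^tU(t-t')\p_xG(t')\,dt'$. Then $\|U(t)f\|_X\lesssim\|f\|_{H^1}$, and
$$
\|\mathcal DG\|_{L^\infty_tL^2\cap L^5}\lesssim\|G\|_N,\qquad \|\mathcal DG\|_X\lesssim\|G\|_N+\|\nabla G\|_N.
$$
\end{proposition}

\begin{proof}
Lemma \ref{lin} and Bernstein's inequality give
\begin{equation}\label{dy}
\|P_KU(t)f\|_{L^4_xL^\infty_{yt}}\lesssim K^{3/4}\|P_Kf\|_2,\qquad \|P_KU(t)f\|_{L^{20/3}_{xyt}}\lesssim K^{1/4}\|P_Kf\|_2.
\end{equation}
By H\"older's inequality, $\|P_KU(t)f\|_Y\lesssim K^{1/2}\|P_Kf\|_2$. Summing over dyadic $K$, for $f$ and for $(1-A_j)f$, proves the first estimate.

Together with the dual of Lemma \ref{lin}(ii), this gives the other two when the integral runs over a fixed interval, and hence gives their $L^\infty_t$ parts. For the remaining parts we use the Christ-Kiselev argument \cite{CK}, adapted to mixed norms as in \cite{MR}. Let $\|G\|_N=1$ and $\omega(x)=\|G(x,\cdot,\cdot)\|_{L^2_{yt}}$, and consider the probability measure $(\iint G^2\omega^{-1}dxdy)\,dt$. By Cauchy-Schwarz, $\|1_{I'}G\|_N\leq2^{-l/2}$ whenever $I'$ has measure $2^{-l}$. At level $l$, the Whitney decomposition of $\{t'<t\}$ for this measure consists of at most $2^l$ rectangles $I'\times I''$ with disjoint $I''$. The fifth powers of the $L^5$ and $Y$ norms are subadditive over disjoint time intervals. So level $l$ contributes $O(2^{l/5-l/2})$, which is summable. For the last estimate, build the measure from $(G,\nabla G)$.
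\end{proof}

The nonlinearity is handled by H\"older's inequality:
\begin{equation}\label{hol}
\|u^kv\|_N\leq\|u\|_S^k\|v\|_{L^5}.
\end{equation}
In the next lemma it is essential that the constant grows only polynomially in $k$.

\begin{lemma}\label{int}
For any function $u$, $\ \|u\|_S^k\lesssim k^5\|u\|_{L^\infty_tL^q}^{k-4}\|u\|_X^4$.
\end{lemma}

\begin{proof}
Let $b_j=4^{j/q}\|u\|_{L^\infty_tL^q}$. The kernel of $A_j$ is a probability density bounded by $4^j$, so $|A_ju|\leq b_j$ by Jensen's inequality. Where $b_{j+1}<|u|\leq b_{j+2}$, we have $|u-A_ju|\geq(1-4^{-1/q})|u|\geq|u|/q$. Therefore
$$
|u|^k\leq b_1^{k-4}|u|^4+q^4\sum_{j\geq0}b_{j+2}^{k-4}|u-A_ju|^4.
$$
Take the $L^{5/4}_xL^{10/3}_{yt}$ norm and use $\sum_j4^{j(k-4)/q}4^{-j}=\sum_j4^{-6j/q}\lesssim q$.
\end{proof}

By \eqref{dy}, H\"older's inequality, and the Sobolev embedding,
$$
\|U(t)f\|_{S(I)}\leq\|U(t)f\|_{L^4_xL^\infty_{yt}}^{2/k}\|U(t)f\|_{L^{10(k-2)/3}_{xyt}}^{1-2/k}\leq C_k|I|^{3/(10k)}\|f\|_{H^1}.
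$$
Thus Proposition \ref{str}, \eqref{hol}, and a contraction in the $L^5$ metric give a solution in $X(I)\subset S(I)$, with $|I|$ and $\|u\|_{X(I)}$ controlled by $k$ and $\|u_0\|_{H^1}$. By approximation with smooth data, it is the solution of \cite{LP1}. In particular it depends continuously on $u_0\in H^1$ and conserves $M$ and $E$. The weighted identities used later are justified by mollifying in space.

\begin{proposition}\label{nl}
Let $u$ be a solution on an interval $I\ni0$.
\begin{itemize}
\item[(i)] If $\|u\|_{S(I)}\leq B$, then $\|u\|_{X(I)}\leq C(k,B)\|u(0)\|_{H^1}$. If $I=\R$, then $u$ scatters. If moreover $v\in L^5$, $\|v\|_{S(I)}\leq B$, and $v_t+\p_x(\Delta v+v^{k+1})=\p_xG$, then
$$
\|u-v\|_{L^\infty_tL^2}\leq C(k,B)\big(\|u(0)-v(0)\|_2+\|G\|_N\big).
$$
\item[(ii)] Let $\|u\|_{L^\infty_tH^1}\leq A$ and $\ve=k^6A^4\|u\|_{L^\infty_tL^q}^{k-4}$. If $\ve$ is below an absolute constant, then $\|u\|_{S(I)}\leq1$ and $\|u(t)-U(t-t')u(t')\|_{H^1}\lesssim\ve A$ for $t,t'\in I$.
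\item[(iii)] Let $u_n$ be solutions on intervals exhausting $I$, with $\|u_n\|_{L^\infty_tH^1}\leq A$ and $u_n(0)\rightharpoonup\phi$. Then the solution $v$ with data $\phi$ exists on $I$, $\|v\|_{L^\infty_tH^1}\leq A$, and $u_n\to v$ in $L^r_{\rm loc}(\R^2\times I)$ for all $r<\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By Minkowski's inequality, $\|\cdot\|_S^{10k/3}$ is superadditive over disjoint time intervals. So $I$ splits into $C(k,B)$ intervals on which $u$ and $v$ are small in $S$. On each one, use Proposition \ref{str} and \eqref{hol} and absorb the nonlinear term. If $I=\R$, the $N$ norms of $F$ and $\nabla F$ on $\{|t|>T\}$ tend to zero, so $U(-t)u(t)$ is Cauchy in $H^1$ as $t\to\pm\infty$.

(ii) On compact subintervals, $\|u\|_X\lesssim A+k\|u\|_S^k\|u\|_X$. As long as $k\|u\|_S^k$ is small this gives $\|u\|_X\lesssim A$, and then $k\|u\|_S^k\lesssim\ve$ by Lemma \ref{int}. The $S$ norm is continuous in the endpoints of the interval, so the bootstrap closes.

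(iii) The $u_n$ are bounded in $S\cap L^5$ on compact intervals, and $\p_tu_n$ is bounded in $H^{-2}$. By Arzel\`a-Ascoli, a subsequence converges in $L^r_{\rm loc}$ to a weak solution with data $\phi$ and the same bounds. By (i), this limit is $v$.
\end{proof}

\section{Compact Solutions}\label{comp}

A nonzero global solution is called \emph{compact} if there is a path $\bx(t)=(x(t),y(t))$ such that $\{u(\cdot+\bx(t),t):t\in\R\}$ is precompact in $H^1$. Such a path exists as soon as every sequence $u(t_n)$ has a subsequence that converges after translations: take $\bx(t)$ to nearly maximize the mass of $u(t)$ in a unit disc.

Let $\theta_c$ be the supremum of the $\theta<1$ for which the solutions in $\W$ with $J\leq\theta$ are uniformly bounded in $S(\R)$. Define $\theta_c^{\rm ev}$ in the same way using only solutions even in $y$. Both numbers are positive by Proposition \ref{nl}(ii). By Lemma \ref{var}(ii) and Proposition \ref{nl}(i), data satisfying \eqref{below} scatter if $\Theta(u_0)<\theta_c$, and likewise in the even class.

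\begin{lemma}\label{sup}
Let $\phi$, $r_n$, and $\phi+r_n$ belong to $\W$, with $r_n\rightharpoonup0$, and let $v$, $w_n$, $u_n$ be the corresponding solutions. Let $I\ni0$ be an interval. If $v$ and $w_n$ are bounded in $S(I)$, then $\limsup\|u_n\|_{S(I)}<\infty$.
\end{lemma}

\begin{proof}
Let $G_n=(v+w_n)^{k+1}-v^{k+1}-w_n^{k+1}$, so that $|G_n|\leq C_k(|v||w_n|^k+|v|^k|w_n|)$. By Proposition \ref{nl}, $w_n$ is bounded in $X(I)$ and tends to zero in $L^r_{\rm loc}$. Approximate $v$ in $L^5$, and $v^k$ in $L^{5/4}_xL^{10/3}_{yt}$, by bounded functions of compact support. H\"older's inequality then gives $\|G_n\|_N\to0$.

Fix $B>\|v\|_{S(I)}+\sup\|w_n\|_{S(I)}$. If the lemma fails, there are intervals $0\in I_n\subset I$ with $\|u_n\|_{S(I_n)}=B$ along a subsequence. By Proposition \ref{nl}(i), $u_n-v-w_n$ is bounded in $X(I_n)$ and tends to zero in $L^\infty(I_n;L^2)$, hence in $L^\infty(I_n;L^q)$. By Lemma \ref{int} it tends to zero in $S(I_n)$. This contradicts the choice of $B$.
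\end{proof}

\begin{proposition}\label{crit}
If $\theta_c<1$, there is a compact solution in $\W$ with $J\leq\theta_c$. If $\theta_c\geq1/2$ and $\theta_c^{\rm ev}<1$, there is a compact solution in $\W$ that is even in $y$.
\end{proposition}

\begin{proof}
By Proposition \ref{nl}(ii), there is $\ve>0$ such that any solution in $\W$ with $\|u\|_{L^\infty(I;L^q)}\leq\ve$ has $\|u\|_{S(I)}\leq1$.

\emph{Step 1.} Let $u_n$ be solutions in $\W$ with $\limsup J(u_n)\leq\theta_c$, $\|u_n\|_{S(\R)}\to\infty$ (infinite values allowed), and $\inf\|u_n(0)\|_q>0$. We claim that a subsequence of $u_n(0)$ converges in $H^1$ after translations.

By Lions' lemma, $u_n(\cdot+\bx_n,0)=\phi+r_n$ with $\phi\neq0$ and $r_n\rightharpoonup0$. Both $J_0$ and, by the Brezis-Lieb lemma, $J$ split over this sum up to $o(1)$. So $\phi$ and $r_n$ have $J_0<1$, and hence $J\geq J_0$. If $r_n\not\to0$, then along a subsequence $J(\phi)$ and $J(r_n)$ stay below a number smaller than $\theta_c$. Lemma \ref{sup} then bounds $u_n$ in $S(\R)$, a contradiction.

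\emph{Step 2.} The definition of $\theta_c$, the choice of $\ve$, and a translation in time provide a sequence as in Step 1. The solution $u$ issued from its limit has $J\leq\theta_c$, and it has infinite $S(\R)$ norm by Lemma \ref{sup}. Using the symmetry $(x,t)\mapsto(-x,-t)$, we may assume $\|u\|_{S([0,\infty))}=\infty$.

Suppose that $\|u(t_n)\|_q\to0$ for some $t_n\to\infty$. Let $t_n'>t_n$ be the first time at which $\|u\|_q=\ve$. By Step 1, translates of $u(t_n')$ converge to the data of a nonzero solution $v$. Continuous dependence shows first that $t_n'-t_n\to\infty$, and then that $\|v(t)\|_q\leq\ve$ for $t\leq0$. So $v\in S((-\infty,0])$. By Lemma \ref{sup}, $\|u\|_{S((-\infty,t_n'])}$ is bounded, which is false.

Thus $\inf_{t\geq0}\|u(t)\|_q>0$, and Step 1 shows that the forward orbit is precompact modulo translations. Any limit of translates of $u(t_n)$, with $t_n\to\infty$, generates a compact solution.

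\emph{Step 3.} In the even class, with $\theta_c^{\rm ev}$ in place of $\theta_c$, only Step 1 changes. If $y_n$ is bounded we take $y_n=0$, and $\phi$ and $r_n$ are even. If $|y_n|\to\infty$, the profiles come in pairs, as in \cite{KoM}:
$$
u_n(0)=\phi(x-x_n,y-y_n)+\phi(x-x_n,-y-y_n)+r_n,
$$
with $r_n$ even and $2J(\phi)+J(r_n)\leq\theta_c^{\rm ev}+o(1)$. Then $J(\phi)<1/2\leq\theta_c$ and $\limsup J(r_n)<\theta_c^{\rm ev}$. Two applications of Lemma \ref{sup} bound $u_n$ in $S(\R)$, so this case does not occur.
\end{proof}

The speed of the center of mass is
$$
V(f)=\frac1{M(f)}\int\Big(\frac{2(k+1)}qf^q-3f_x^2-f_y^2\Big).
$$
When $\gamma=1$, it equals
\begin{equation}\label{V}
V=(k+1)\nu-\tfrac k4(3\alpha+\beta)=\nu-\tfrac k4\big[3(\alpha-\nu)+(\beta-\nu)\big].
\end{equation}

\begin{lemma}\label{speed}
A compact solution has infinite $S$ norm on every half-line. Its path may be taken Lipschitz, and then, uniformly in $t_0$,
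$$
x(t_0+T)-x(t_0)=\int_{t_0}^{t_0+T}V(u(t))\,dt+o(T)\qquad\text{as }T\to\infty.
$$
\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{nl}(i), since $\inf_t\|u(t)\|_5>0$.

The map $t\mapsto u(t)\in H^{-2}$ is Lipschitz, while $\|u(t)-u(t')\|_{H^{-2}}$ is bounded below when $|\bx(t)-\bx(t')|$ is large. So $\bx$ has bounded oscillation on unit intervals, and we may replace it by a piecewise linear interpolant.

Finally, let $\psi=R\arctan((x-x(t))/R)$. By precompactness,
$$
\frac d{dt}\int\psi u^2=\int\psi_x\Big(\frac{2(k+1)}qu^q-3u_x^2-u_y^2-\dot xu^2\Big)+\int\psi_{xxx}u^2=M(V-\dot x)+o_R(1),
$$
uniformly in $t$ as $R\to\infty$. Since $|\int\psi u^2|\leq2RM$, integration gives the formula.
\end{proof}

\section{Large Powers: Proof of Theorem \ref{large}}\label{seclarge}

In this section all constants are absolute, $k$ is large, and $o(1)$ refers to $k\to\infty$.

The best constant in $\|f\|_q^2\leq C_q\|f\|_{H^1}^2$ is comparable to $q$. The upper bound is classical, and the lower bound follows by testing with $\min(q,\log_+(1/|\bx|))$. By \eqref{sob}, $C_q=d^{-k/q}$, so
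$$
d\simeq k^{-1},\qquad m\simeq k^{-2},\qquad 1-o(1)\leq\|Q\|_q\leq1.
$$

Suppose that $\theta_c<1$, and rescale the solution $u$ of Proposition \ref{crit} so that $\gamma=1$. Then $\nu\leq g\leq e<1$. Define the following functions of time:
$$
\sigma=1-\nu,\qquad h=\frac{\|u\|_{H^1}^2}d,\qquad n=\frac{\|u\|_q^2}{\|Q\|_q^2},\qquad \mu=n^{k/2},\qquad \delta=1+\log\frac1\mu.
$$
By \eqref{sob} and $e<1$,
\begin{equation}\label{h}
1-2\delta/k\leq n\leq h\leq1-2\sigma/q,\qquad 1-e\leq\sigma\leq2.
\end{equation}
Set $z=\Delta u-u+F$, so that the equation becomes $u_t+u_x=-z_x$.

\begin{lemma}\label{el}
At all times:
\begin{itemize}
\item[(i)] $\|F\|_1\leq d\mu$, and $\|\p_tP_{\leq K}u\|_\infty\lesssim K^3$ for $K\geq1$;
\item[(ii)] $u=(1-\Delta)^{-1}\Phi+r$, where $\Phi=|u|^ku/\mu$, $\|\Phi\|_1\leq d$, and $\|r\|_{H^1}\lesssim\sqrt\delta/k$;
\item[(iii)] $\|z\|_{H^{-1}}\leq\sqrt{2d}\,\sigma$.
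\end{itemize}
\end{lemma}

\begin{proof}
By H\"older's inequality, $\|F\|_1\leq m^{1/k}(dn^{q/2})^{1-1/k}\leq d\mu$. The second bound in (i) follows from the equation and Bernstein's inequality.

The dual of \eqref{sob} gives $\||u|^{k+1}\|_{H^{-1}}^2\leq dn^{k+1}$, and the same holds for $F$ and $|u|^ku$. Since $\int u\Phi=dn$, expanding the square yields $\|r\|_{H^1}^2\leq d(h-2n+n)\leq2d\delta/k$. Similarly, with $b=2\sigma/q$,
$$
\|z\|_{H^{-1}}^2\leq d\,(n^{k+1}-2\nu+h)\leq d\big((1-b)^{k+1}+(1-b)-2+2\sigma\big)\leq2d\sigma^2.
$$
The last step uses $(1-b)^{k+1}\leq1-(k+1)b+\frac12k(k+1)b^2$.
\end{proof}

\begin{lemma}\label{peak}
There are $C_1,c_1>0$ such that $\|P_{\leq K}u(t)\|_\infty\geq c_1k^{-1}\log K$ whenever $C_1\delta(t)\leq\log K\leq k$.
\end{lemma}

\begin{proof}
Let $v=P_{\leq K}u$. By Lemma \ref{el}(ii), $\|u-v\|_2\lesssim(d+\|r\|_{H^1})/K$. So $\gamma(u-v)\leq C\delta K^{-2}\leq K^{-1}$ if $C_1$ is large. Since also $g(u-v)\leq1$, \eqref{gn} gives $\|u-v\|_q\leq\|Q\|_qK^{-1/q}$. Hence
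$$
\|v\|_q\geq\|Q\|_q\big(\mu^{1/k}-K^{-1/q}\big)\geq\|Q\|_q\Big(\frac{\log K}{2q}-\frac\delta k\Big)\gtrsim\frac{\log K}k.
$$
We conclude from $\|v\|_q^q\leq m\|v\|_\infty^k\leq\|v\|_\infty^k$ and $k^{-2/k}\gtrsim1$.
\end{proof}

The next two lemmas show that $\mu$ cannot stay small, even for a very short time.

\begin{lemma}\label{gap}
There is $c_2\in(0,1)$ such that every time is within $e^{-c_2k}$ of the set $\mathcal T=\{t:\mu(t)\geq k^{-10}\}$.
\end{lemma}

\begin{proof}
Let $(t_1,t_2)$ be a component of $\R\setminus\mathcal T$. On it, Proposition \ref{nl}(ii) applies with $A=\sqrt d$ and $\ve\leq k^{-3}$. By Lemma \ref{speed} the component is therefore bounded. Put $\tau=t_2-t_1$. At both endpoints $\delta\lesssim\log k$, so by \eqref{h}
$$
\langle U(\tau)u(t_1),u(t_2)\rangle_{H^1}=\|u(t_2)\|_{H^1}^2+o(d)\geq d-o(d).
$$
On the other hand, Lemma \ref{el}(ii) bounds the left side by $d^2\|\mathcal K_\tau\|_\infty+o(d)$, where $\mathcal K_\tau$ is the kernel of $U(\tau)(1-\Delta)^{-1}$. By Lemma \ref{lin}(i), the dyadic piece of $\mathcal K_\tau$ at frequency $K\geq1$ is $O(\min(1,\tau^{-2/3}K^{-2}))$. Thus $\|\mathcal K_\tau\|_\infty\lesssim1+\log_+(1/\tau)$. It follows that $\log(1/\tau)\gtrsim1/d\gtrsim k$.
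\end{proof}

\begin{lemma}\label{window}
There are $c_3,\mu_0>0$ such that every interval of length $e^{-c_3k}$ contains a time at which $\mu\geq\mu_0$.
\end{lemma}

\begin{proof}
Take a dyadic $K_2\simeq e^{c_2k/4}$. Lemma \ref{peak} gives $\|P_{\leq K_2}u\|_\infty\gtrsim1$ on $\mathcal T$. By Lemmas \ref{gap} and \ref{el}(i), the same holds at all times. For a dyadic $K_1\simeq e^{c_3k}$ we have $\|P_{\leq K_1}u\|_\infty\lesssim\sqrt{d\log K_1}\lesssim\sqrt{c_3}$. So, if $c_3$ is small,
\begin{equation}\label{band}
\sum_{K_1<K\leq K_2}\|P_Ku(t)\|_\infty\gtrsim1\qquad\text{for all }t.
\end{equation}

Suppose that $\mu\leq\mu_0$ on an interval $I$ of length $e^{-c_3k}$. For each $K$ in \eqref{band}, split $I$ into intervals $I'$ of length comparable to $\mu_0^{-1}K^{-3}$, which is possible for large $k$. Let $a_K(t)=\|P_Ku(t)\|_{H^1}$. For any $t'\in I'$, Duhamel's formula and Lemmas \ref{lin}(i) and \ref{el}(i) give
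$$
\|P_Ku\|_{L^5(\R^2\times I')}\lesssim\|P_Ku(t')\|_2+|I'|K^2\sup_{I'}\|F\|_1\lesssim K^{-1}(a_K(t')+d).
$$
By the inequalities of Bernstein and H\"older,
$$
\frac1{|I'|}\int_{I'}\|P_Ku\|_\infty\,dt\lesssim K^{2/5}|I'|^{-1/5}K^{-1}(a_K(t')+d)\lesssim\mu_0^{1/5}(a_K(t')+d).
$$
Average in $t'$, and sum over $I'$ and over the $O(k)$ values of $K$. Since $\sum_Ka_K\lesssim\sqrt{kd}\lesssim1$, the mean over $I$ of the left side of \eqref{band} is $O(\mu_0^{1/5})$. This is impossible if $\mu_0$ is small.
\end{proof}

We can now follow the spike.

\begin{lemma}\label{pos}
There is a $C^1$ function $\tilde x(t)$ such that $\tilde x(t)-x(t)$ is bounded and $|\tilde x'(t)-1|\lesssim k^{9/10}\sigma(t)$.
\end{lemma}

\begin{proof}
Let $K=k^{1/20}$, $v=P_{\leq K}u$, and $\lambda=c_1\log K/(4k)$. We first show that, at all times,
\begin{equation}\label{level}
\|v\|_\infty\geq3\lambda,\qquad \operatorname{diam}\{|v|\geq\lambda\}\lesssim1.
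\end{equation}

Consider a time at which $\mu\geq\mu_0$. Then $\delta\lesssim1$, and $\|v\|_\infty\geq4\lambda$ by Lemma \ref{peak}. Take a partition $\sum\chi_j^2=1$ with $\chi_j$ supported in a unit disc $B_j$ and $\sum|\nabla\chi_j|^2\lesssim1$. Then $\sum\|\chi_ju\|_{H^1}^2\leq d+Cm$. By H\"older's inequality and \eqref{sob},
$$
dn\mu=\sum_j\int\chi_j^2|u|^q\leq\sum_j\|u\|_{L^q(B_j)}^k\|\chi_ju\|_q^2\leq\mu(d+Cm)\max_j\frac{\|u\|_{L^q(B_j)}^k}{\|u\|_q^k}.
$$
So the maximum is at least $1-C/k$. For the maximizing disc $B$ we get $\int_{B^c}|u|^q\lesssim d/k$, and H\"older's inequality gives $\int_{B^c}|\Phi|\lesssim k^{-2}$. The kernel of $P_{\leq K}(1-\Delta)^{-1}$ is $O(\log K)$ everywhere and $O(1)$ outside the unit disc. By Lemma \ref{el}(ii), at distance at least $1$ from $B$,
$$
|v|\lesssim d+k^{-2}\log K+\sqrt{\log K}\,\|r\|_{H^1}=o(\lambda).
$$
By Lemmas \ref{window} and \ref{el}(i), at an arbitrary time $v$ differs by $O(K^3e^{-c_3k})=o(\lambda)$ from its value at a time of this kind. This proves \eqref{level}.

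Now put $\rho=(|v|-\lambda)_+^2$ and $\tilde x=\int x\rho\big/\!\int\rho$. By precompactness, the support of $\rho$ stays within a bounded distance of $\bx(t)$, so $\tilde x-x(t)$ is bounded. Since $v_t+v_x=-P_{\leq K}z_x$,
$$
(\tilde x'-1)\int\rho=-2\int(x-\tilde x)(|v|-\lambda)_+\operatorname{sgn}(v)\,P_{\leq K}z_x.
$$
Bernstein's inequality and Lemma \ref{el}(iii) give
$$
\|v\|_\infty\lesssim K/k,\qquad \|\nabla v\|_\infty\lesssim K^2/k,\qquad \|P_{\leq K}z_x\|_\infty\lesssim K^3k^{-1/2}\sigma.
$$
By \eqref{level}, the right side of the identity is $O(K^4k^{-3/2}\sigma)$. Also $\rho\geq\lambda^2\gtrsim k^{-2}$ on a disc of radius $\gtrsim K^{-2}$, so $\int\rho\gtrsim k^{-2}K^{-4}$. Hence $|\tilde x'-1|\lesssim K^8k^{1/2}\sigma=k^{9/10}\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
By \eqref{V} and Lemma \ref{var}(iii), $1-V\geq\frac k2(g-\nu)$. We claim that $g-\nu\geq\sigma/4$.

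If $\nu\geq1/4$, then \eqref{gn} gives $g\geq\nu^{2/k}\geq\sqrt\nu$, so $g-\nu\geq\sigma/3$. Suppose that $\nu<1/4$. Since $kg-2\nu$ is conserved, $g$ varies in time by at most $4/k$. On $\mathcal T$ we have $g\geq n^{q/k}=1-o(1)$. Hence $g-\nu\geq1/2\geq\sigma/4$, and the claim follows.

By Lemma \ref{pos} and \eqref{h}, if $k$ exceeds an absolute constant, then for all $t$
$$
\tilde x'-V\geq\big(k/8-Ck^{9/10}\big)\sigma\geq1-e>0.
$$
But Lemmas \ref{speed} and \ref{pos} give $\tilde x(T)-\int_0^TV\,dt=o(T)$ as $T\to\infty$. This contradiction shows that $\theta_c=1$.
\end{proof}

\section{Odd Powers: Proof of Theorem \ref{odd}}\label{secodd}

Theorems \ref{odd} and \ref{blow} both follow from one rigidity statement.

\begin{proposition}\label{rig}
Let $k\geq5$ be odd, and let $u$ be a compact solution with $\gamma=1$ and $e<1$. Then $u$ is not even in $y$, and $\inf_t|V(u(t))|=0$.
\end{proposition}

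Until its proof is complete, $u$ is such a solution and constants may depend on $u$ and $k$. Since $F\geq0$ and the orbit is precompact, there is $c_0>0$ such that, for all $t$ and all large $\rho$,
\begin{equation}\label{mass}
\int_{|\bx-\bx(t)|\leq\rho}F\geq c_0,\qquad\text{while}\qquad\lim_{\rho\to\infty}\sup_t\int_{|\bx-\bx(t)|>\rho}F=0.
\end{equation}

\begin{lemma}\label{strip}
For each $D_0>0$, the set $\{t:|t-t_0|\leq T,\ |y(t)-y(t_0)|\leq D_0\}$ has measure $o(T)$ as $T\to\infty$, uniformly in $t_0$.
\end{lemma}

\begin{proof}
We have $\int(u_y^2-\frac k{2q}u^q)=\frac k4m(\beta-\nu)$. By Lemma \ref{var}(iii) and precompactness, this has a fixed sign and modulus at least some $c>0$.

Let $\Pi$ be a smooth projection onto $x$-frequencies $|\xi|\lesssim1/R$, with real even symbol, and let $\Pi'=1-\Pi$. The operator $\p_x^{-1}\Pi'$ is bounded on $L^2$. For $\psi=D\arctan((y-y(t_0))/D)$, set
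$$
\mathcal V(t)=\int\psi\,u_y\,\p_x^{-1}\Pi'u,\qquad\text{so that }|\mathcal V|\leq C(D,R).
$$
With $w=\Delta u+F$ we have $u_t=-w_x$, and integration by parts gives
\begin{align*}
\mathcal V'&=-\int\psi'w\,\Pi'u-2\int\psi w\,\Pi'u_y\\
&=2\int\psi'u_y\Pi'u_y-\frac12\int\psi'''u\,\Pi'u-\frac kq\int\psi'u^q+\int F(\psi'\Pi u+2\psi\Pi u_y).
\end{align*}
By precompactness, $\sup_t\|\Pi u\|_{H^1}\to0$ as $R\to\infty$. Using precompactness again, together with $|\psi''|+|\psi'''|\lesssim1/D$, we obtain
$$
\mathcal V'=\tfrac k2m\,\psi'(y(t))(\beta-\nu)+o_D(1)+C(D)\,o_R(1),
$$
uniformly in $t$ and $t_0$. If $D\geq D_0$, then $\psi'(y(t))\geq1/2$ on the set in the statement. Average over $|t-t_0|\leq T$, and let $T$, then $R$, then $D$ tend to infinity.
\end{proof}

\begin{lemma}\label{row}
The oscillation of $y(t)$ on intervals of length $T$ is $o(T)$ as $T\to\infty$, uniformly in the interval.
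\end{lemma}

\begin{proof}
Let $I=[t_0,t_0+T]$, $\ve=T^{-1/3}$, $P=\exp(\ve^{-2}\Delta)$, and $f=P\int_IF\,dt$. Then $f\geq0$ and $\|f\|_1\lesssim T$. The equation gives
$$
f_x=Pu(t_0)-Pu(t_0+T)-\int_I\p_x\Delta Pu\,dt.
$$
The symbols of $P$ and $T\p_x\Delta P$ are $O(\exp(-|\zeta|^2/2\ve^2))$, so $\|f_x\|_2=o(1)$ by precompactness.

Since the path is Lipschitz, \eqref{mass} gives $f(\bx(t))\gtrsim\ve^2\cdot\ve^{-1}=\ve$ for every $t\in I$. Integrate the inequality $\sup_xf^{3/2}\leq\frac32\int f^{1/2}|f_x|\,dx$ over the range of $y(t)$:
$$
\ve^{3/2}\operatorname{osc}_Iy\lesssim\|f\|_1^{1/2}\|f_x\|_2=o(T^{1/2}).
$$
As $\ve^{3/2}=T^{-1/2}$, this is the claim.
\end{proof}

We shall test the equation against the following free waves. Fix real Schwartz functions $a,b$ with $a\geq0$, $\int a=1$, $b(0)=1$, $\operatorname{supp}\hat a\subset[-\frac12,\frac12]$, and $\operatorname{supp}\hat b\subset\{1\leq|\eta|\leq2\}$. For $L\geq\ell\geq1$, let
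$$
G_L(s)=U(s)\big[L^{-1}a(x/L)\,b(y/\ell)\big].
$$

\begin{lemma}\label{wave}
Uniformly in $L\geq\ell\geq1$,
\begin{align}
|G_L(\bx,s)|&\lesssim\frac{1_{\{|x|\leq10|s|/\ell^2\}}}{L+|s|/\ell^2}+\frac1L\Big\langle\frac xL\Big\rangle^{-2},\label{w1}\\
|G_L(\bx,s)|&\lesssim L^{-1}\langle y/\ell\rangle^{-2}\qquad\text{if }|s|\leq L\ell^2.\label{w2}
\end{align}
\end{lemma}

\begin{proof}
Up to a constant, $LG_L$ is the oscillatory integral with amplitude $\hat a(\xi)\hat b(\eta)$ and phase
$$
\frac xL\xi+\frac y\ell\eta+\frac s{L\ell^2}(\xi\eta^2+\kappa\xi^3),\qquad\kappa=\frac{\ell^2}{L^2}\leq1.
$$
On the support of the amplitude, the Hessian of $\xi\eta^2+\kappa\xi^3$ has determinant $12\kappa\xi^2-4\eta^2\leq-1$. Stationary phase gives $|LG_L|\lesssim\langle s/L\ell^2\rangle^{-1}$. If $|x|\geq10|s|/\ell^2$, the $\xi$-derivative of the phase is at least $|x|/2L$ in modulus, and we integrate by parts in $\xi$. This proves \eqref{w1}. For \eqref{w2}, integrate by parts in $\eta$.
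\end{proof}

\begin{proof}[Proof of Proposition \ref{rig}]
If $u$ is even in $y$, precompactness forces $y(t)$ to be bounded, contrary to Lemma \ref{strip}.

Suppose that $\inf|V|>0$. By Lemma \ref{speed}, after replacing $x(t)$ by its mean over $[t,t+T_0]$ with $T_0$ large, we may assume that $\dot x$ has a fixed sign and $c\leq|\dot x|\leq C$. Let $\ell^2\geq20/c$, and for $\bz=(z_1,z_2)$ define
$$
H_L(t,\bz,s)=G_L\big(\bz+\bx(t)-\bx(t-s),\,s\big).
$$

\emph{Step 1: uniform bounds.} The function $\vartheta(s)=z_1+x(t)-x(t-s)$ has a unique zero $s_0$, and $|\vartheta(s)|\geq c|s-s_0|$. The first term in \eqref{w1} therefore contributes only when $|s|\simeq|s_0|$ and $|s-s_0|\lesssim|s_0|/\ell^2$. Consequently
\begin{equation}\label{H1}
\int_\R|H_L|\,ds\leq C_*,
\end{equation}
with $C_*$ independent of $t,\bz,\ell,L$. If $|\bz|\leq\rho$ and $|s|\geq AL$ with $A\geq2\rho/c$, then $|\vartheta(s)|\geq c|s|/2$ and the first term is absent. So
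\begin{equation}\label{H2}
\int_{|s|\geq AL}|H_L|\,ds\lesssim1/A\qquad(|\bz|\leq\rho).
\end{equation}

\emph{Step 2: the short wave.} Fix $\rho$ and a large $A$, and let $|\bz|\leq\rho$ and $|s|\leq A\ell$. We have $\|G_\ell(s)-G_\ell(0)\|_\infty\lesssim|s|\ell^{-4}$. By Lemma \ref{row}, $b((z_2+y(t)-y(t-s))/\ell)\to1$ uniformly as $\ell\to\infty$. Hence, for large $\ell$ and uniformly in $t$,
\begin{equation}\label{H3}
\int_{|s|\leq A\ell}H_\ell\,ds=\int_{|s|\leq A\ell}\frac1\ell\,a\Big(\frac{\vartheta(s)}\ell\Big)ds+o(1)\geq c_*:=\frac1{2C}.
\end{equation}

\emph{Step 3: the long wave.} Fix also $\ell$ with $\ell^2\geq A$. By \eqref{w2} and Lemma \ref{strip}, uniformly in $t$ and $|\bz|\leq\rho$,
\begin{equation}\label{H4}
\int_{|s|\leq AL}|H_L|\,ds\lesssim\frac1L\int_{|s|\leq AL}\Big\langle\frac{z_2+y(t)-y(t-s)}\ell\Big\rangle^{-2}ds\to0\quad\text{as }L\to\infty.
\end{equation}

\emph{Step 4: conclusion.} Define the bounded function
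$$
\Lambda(t,s)=\int F(\bx(t)+\bz,t)\,(H_\ell-H_L)(t,\bz,s)\,d\bz.
$$
Choose $\rho$ so that the tail in \eqref{mass} is at most $c_0c_*/(8C_*)$. Then choose $A$, $\ell$, and $L$ large, in this order. By \eqref{H1}--\eqref{H4} and $F\geq0$,
\begin{equation}\label{low}
\int_{-\tau}^\tau\Lambda(t,s)\,ds\geq\frac{c_0c_*}2-\frac{c_0c_*}4=\frac{c_0c_*}4\qquad\text{for all }t\in\R,\ \tau\geq AL.
\end{equation}

On the other hand, $G_\ell(0)$ and $G_L(0)$ have the same integral in $x$, so $G_\ell(0)-G_L(0)=\p_x\chi$ for a Schwartz function $\chi$. The equation gives
$$
\int_{-\tau}^\tau\Lambda(t_0+s,s)\,ds=\Big[\int u(\bx+\bx(t_0),t_0+s)\,U(s)\chi\,d\bx\Big]_{s=-\tau}^{s=\tau}.
$$
The right side tends to zero as $\tau\to\infty$, uniformly in $t_0$. Indeed, $U(s)\chi$ is bounded in $L^2$ and tends to zero in $L^\infty$, and the orbit is precompact in $L^2$ modulo translations. Now average over $t_0\in[0,T]$. The average of the left side differs from that of $\int_{-\tau}^\tau\Lambda(t_0,s)\,ds$ by $O(\tau^2/T)$. Letting $T\to\infty$ and then $\tau\to\infty$, we contradict \eqref{low}.
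\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
(i) Suppose that $\theta_c<\Theta_k$, and rescale the solution of Proposition \ref{crit} so that $\gamma=1$. With $r_k=\lambda_k^{2/(k-2)}$,
$$
e<\Theta_k^{1/s_k}=\frac{kr_k-2r_k^{k/2}}{k-2}<1.
$$
On the closure of the translated orbit, $r=\sqrt{\alpha\beta}$ lies in $(0,1)$, and $(k-2)e\geq kr-2r^{k/2}$ by \eqref{gn}. The right side increases on $[0,1]$, so $r<r_k$. Then \eqref{V} gives
$$
V\leq(k+1)r^{k/2}-\tfrac{\sqrt3}2kr=(k+1)\,r\,\big(r^{k/2-1}-\lambda_k\big)<0.
$$
By compactness $\sup_tV<0$, contrary to Proposition \ref{rig}. Thus $\theta_c\geq\Theta_k$.

For the size of $\Theta_k$, the inequality $\log(1+t)\geq t-t^2/2$ yields
$$
\log\Theta_k\geq\frac2k\Big(\log\lambda_k+1-\lambda_k-\frac{(1-\lambda_k)^2}{k-2}\Big).
$$
The right side increases to $0$ with $k$, and at $k=5$ it exceeds $-0.03>\log0.97$.

(ii) By (i), $\theta_c>1/2$. If $\theta_c^{\rm ev}<1$, Proposition \ref{crit} gives an even compact solution in $\W$. After rescaling, this contradicts Proposition \ref{rig}.
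\end{proof}

\section{Blow-up: Proof of Theorem \ref{blow}}\label{secblow}

By time reversal, it suffices to exclude that $u$ is bounded in $H^1$ on $[0,T_+)$. In that case $T_+=\infty$.

When $u_0$ is rescaled to $\gamma=1$, we have $e<1<g$, and so $\nu>g$. This last inequality is scale invariant. Rescale instead so that $J(u_0)\leq\theta$ for some $\theta\in[0,1)$, and let $A=\sup_{t\geq0}\|u(t)\|_{H^1}$. Then $u_0$ belongs to
$$
\mathcal B=\{f\neq0:\ J\leq\theta,\ \nu\geq g\}.
$$
On $\mathcal B$ we have $\Gamma\geq1$, by \eqref{gn}. If $f\neq0$ and $\nu=g$, then $J=J_0\geq\Gamma\geq1$. Hence $\mathcal B$ is invariant under the flow.

\begin{lemma}\label{wl}
Every bounded sequence $f_n$ in $\mathcal B$ has a subsequence that, after translations, converges weakly to an element of $\mathcal B$.
\end{lemma}

\begin{proof}
By the profile decomposition of \cite[Proposition 3.1]{HK}, along a subsequence there are weak limits $\phi^j$ of translates of $f_n$ such that
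$$
\sum\gamma(\phi^j)\leq\lim\gamma(f_n),\qquad\sum g(\phi^j)\leq\lim g(f_n),\qquad\sum\nu(\phi^j)=\lim\nu(f_n).
$$
Since $\Gamma(f_n)\geq1$, the numbers $\nu(f_n)\geq g(f_n)$ are bounded below, so some profile is nonzero. Also $\sum J(\phi^j)\leq\theta$ and $\sum(\nu-g)(\phi^j)\geq0$.

A nonzero profile with $J\leq0$ has $e<0$, hence $\nu>g$, and so lies in $\mathcal B$. If there is no such profile, then all profiles have $J\leq\theta$, and some nonzero one has $\nu\geq g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blow}]
Let $\mathcal A$ be the set of data in $\mathcal B$ whose solutions exist on $\R$ and are bounded by $A$ in $H^1$. Lemma \ref{wl} and Proposition \ref{nl}(iii), applied to $u(t_n)$ with $t_n\to\infty$, show that $\mathcal A$ is not empty. They also show that every sequence in $\mathcal A$ has a weak limit in $\mathcal A$, up to translations and a subsequence.

For a sequence minimizing $M$ on $\mathcal A$, this convergence is strong in $L^2$, and hence in $L^q$. So the minimum is attained. Among the minimizers, take a sequence minimizing $E$. The convergence is then strong in $H^1$, so this second minimum is attained too.

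Let $v$ be the solution issued from a minimizer. Each sequence $v(t_n)$ is again minimizing, so $v$ is compact. Rescale it so that $\gamma=1$. Then $e<1$, because either $e\leq0$ or $\Theta\leq\theta$. Also $g\geq1$, because $\Gamma\geq1$. Lemma \ref{var}(iii) and \eqref{V} now give $V(v(t))>\nu>1$ for all $t$. This contradicts Proposition \ref{rig}.
\end{proof}

\end{document}
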